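\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fact}[teo]{Fact}

\title[Robust transitivity beyond Anosov flows]{Robust transitivity beyond Anosov flows in hyperbolic 3-manifolds and circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct robustly transitive diffeomorphisms of closed hyperbolic 3-manifolds whose center-stable bundle has non-torsion Euler class. No lift or iterate of these maps can be deformed, keeping a dominated splitting, to a collapsed Anosov flow. They are obtained from a second family of examples: every circle bundle over a higher genus surface which satisfies the Milnor--Wood inequality carries a robustly transitive diffeomorphism that is pseudo-Anosov in the base. The appendix contains the geometry of a smoothed cone on which the construction rests.
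\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed 3-manifold $M$ is \emph{robustly transitive} if all diffeomorphisms $C^1$-close to it have a dense orbit. By a theorem of D\'iaz, Pujals and Ures \cite{DPU}, such a map, or its inverse, is \emph{partially hyperbolic}. That is, it preserves a continuous splitting $TM=E^{cs}\oplus E^u$ into a plane field and a line field, and for some $n>0$
\[
\|Df^n|_{E^u(\xi)}\|>\max\{1,\|Df^n|_{E^{cs}(\xi)}\|\}\qquad\text{for all }\xi\in M.
\]
It is \emph{strongly partially hyperbolic} if $E^{cs}$ has a further dominated splitting $E^s\oplus E^c$ with $E^s$ contracted.

This theorem is a principal reason for classifying partially hyperbolic maps in dimension three. One would like to know which manifolds support robust transitivity, and what the examples look like (see \cite[Section 2]{Pot}).

In the strong case there is now an answer. The examples of \cite{BGHP} showed that pseudo-Anosov classes occur on unit tangent bundles, and Barthelm\'e, Fenley, Frankel and Potrie \cite{BFFP} proved that these classes force dynamical incoherence. Such maps are nevertheless \emph{collapsed Anosov flows} \cite{BFP}, that is, strongly partially hyperbolic maps modelled on a self orbit equivalence of an Anosov flow. Fenley and Potrie \cite{FP} proved that every transitive strongly partially hyperbolic diffeomorphism is of this kind when $\pi_1(M)$ has exponential growth.

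Robust transitivity does not imply strong partial hyperbolicity \cite{BV}. However, the examples of \cite{BV} are deformations of strongly partially hyperbolic maps inside the center-stable leaves. So one could hope that the classification still describes robustly transitive maps up to deformation. Hyperbolic manifolds are the most favorable case, since their mapping class groups are finite. Our main result is that the hope fails there.

Call a pseudo-Anosov homeomorphism of a closed oriented surface \emph{principal} if it preserves orientation and all its singularities have three prongs.

\begin{thmintro}\label{t.A}
Let $\varphi$ be a principal pseudo-Anosov map whose action on first homology has no root of unity as an eigenvalue. Then a finite cover of its mapping torus, which is a closed hyperbolic 3-manifold, carries a smooth robustly transitive partially hyperbolic diffeomorphism $f$ for which $E^{cs}$ has non-torsion Euler class.

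Consequently, no finite lift of an iterate of $f$ can be joined to a strongly partially hyperbolic diffeomorphism by a path of diffeomorphisms with a dominated splitting.
\end{thmintro}

The hypotheses hold for random mapping classes in every genus $g\geq2$ \cite{GM,Riv}. Theorem \ref{t.A} is deduced from a result about Seifert manifolds.

\begin{thmintro}\label{t.B}
Let $M$ be an oriented circle bundle over a closed oriented surface $S$ of genus $g\geq 2$, with Euler number $e$ satisfying $|e|\leq 2g-2$. Let $\varphi$ be a principal pseudo-Anosov map of $S$. Then $M$ carries a smooth robustly transitive partially hyperbolic diffeomorphism which induces a positive power of $\varphi$ in the base.
\end{thmintro}

These are exactly the bundles which have a foliation transverse to the fibers \cite{Wood}. Among them, only those for which $e$ is a non-zero divisor of $2g-2$ carry an Anosov flow \cite{Ghys} or a transitive strongly partially hyperbolic diffeomorphism \cite{HaPS}.

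Here is the idea. As in \cite{BGHP}, we combine the action of a mapping class on directions with a geodesic flow, but we use the flat metric of $\varphi$ with its cone points smoothed. Away from those points the dynamics is a version of the example of \cite{HHU} on $\mathbb T^3$. There, the vertical component of the geodesic flow plays no role in the splitting $E^{cs}\oplus E^u$, so it can be turned off and turned on again with the opposite sign. At each cone point we may therefore use either the geodesic flow or its mirror image. These choices give all the Euler numbers, much as folded hyperbolic structures do \cite{GKW}.

The proof of transitivity uses volume estimates in the spirit of \cite{BI,BV}, Handel's idea of global shadowing \cite{Han}, and the blenders of \cite{BD96}. The passage to hyperbolic manifolds makes concrete an analogy between the two settings pointed out in \cite{BFFP} and \cite[Section 5]{Pot}. When $e=0$, the maps in the two theorems are return maps of a single flow to different cross sections.

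We do not claim that the manifolds in Theorem \ref{t.A} have no Anosov flows. This and other limitations are discussed in section \ref{s.further}.

\section{Some preliminaries}\label{s.prelim}

Let $\varphi:S\to S$ be principal, with stretch factor $\lambda$. It has $4g-4$ singularities, which are cone points of angle $3\pi$ of a flat metric. The flat charts $(x,y)$ are defined up to sign and translation, and in them $D\varphi=\pm\mathrm{diag}(\lambda,\lambda^{-1})$. After replacing $\varphi$ by a power, we assume throughout that:
\begin{itemize}
\item $\varphi$ fixes every singularity and every separatrix;
\item $\varphi$ has a regular fixed point $o$ with $D_o\varphi=-\mathrm{diag}(\lambda,\lambda^{-1})$.
\end{itemize}
To find $o$, take the connected branched double cover which orients the foliations. Let $\iota$ be its involution and $\hat\varphi$ the lift preserving the orientations. For large $n$, the image of a small regular rectangle by $\iota\hat\varphi^n$ crosses that rectangle. This gives a fixed point of $\iota\hat\varphi^n$, and we let $o$ be its projection.

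On the universal cover $\tilde S$, let $d$ be the flat distance. Let $d_x,d_y$ be the pseudo-distances obtained by minimizing $\int|dx|$ and $\int|dy|$ over paths. The following is classical (see \cite{FLP}).

\begin{fact}\label{f.trees}
The quotients of $\tilde S$ by $d_x$ and $d_y$ are real trees. Horizontal segments embed isometrically in the first, and vertical segments in the second. One has $\max\{d_x,d_y\}\leq d\leq d_x+d_y$. Lifts of $\varphi$ multiply $d_x$ by $\lambda$ and $d_y$ by $\lambda^{-1}$. Horizontal and vertical half-leaves are dense in $S$, and none joins two singularities.
\end{fact}

On the cone of angle $3\pi$, let $r$ be the distance to the vertex and use charts centered at the vertex. The vector field $x\partial_x-y\partial_y$ is preserved by three reflections. The axis of each consists of one vertical and one horizontal separatrix. The next lemma is proved in Appendix \ref{appendix}.

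\begin{lema}\label{l.cone}
There are a complete plane $\Pi$, with metric $d\rho^2+J(\rho)^2d\theta^2$ of curvature $-k\leq0$, and a smooth vector field $Z$ on $\Pi$ such that:
\begin{enumerate}
\item $k>0$ in the interior of $D=\{\rho\leq1\}$, and the rest of $\Pi$ is isometric to a region $\{r\geq r_0\}$ of the cone;
\item $Z=x\partial_x-y\partial_y$ outside $D$, and $Z$ is invariant under the three reflections;
\item $|\dv Z|+|\nabla^2Z|\leq Ck$ for some constant $C$.
\end{enumerate}
\end{lema}

We need two results from hyperbolic dynamics. For the first, consider linear systems $w'=A(\tau)w$ on $\R^3$, with a fixed bound on the norm and the Lipschitz constant of $A$. They form a compact space for locally uniform convergence, on which time translation acts.

\begin{teo}[\cite{SS}]\label{t.SS}
Let $\cA$ be a compact invariant set of such systems. Suppose that none has a non-zero bounded solution, and that the stable dimension is the same over all minimal subsets of $\cA$. Then $\cA$ is uniformly hyperbolic.
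\end{teo}

By the usual cone argument, every invariant set close to $\cA$ is then hyperbolic as well, and its splitting is close to that of $\cA$.

In the second result, and below, $W^s$ and $W^u$ are the invariant manifolds of a whole periodic orbit. We use the same letter for an orbit and its continuation.

\begin{teo}[\cite{BDK,BDV}]\label{t.blender}
Let $P,Q$ be hyperbolic periodic orbits of a diffeomorphism $f$ of a closed 3-manifold, with stable dimensions $2$ and $1$. Suppose that $W^u(P)\cap W^s(Q)$ and $W^u(Q)\cap W^s(P)$ are non-empty, and that $P$ has a transverse homoclinic point. Then $f$ is in the closure of a $C^1$-open set of diffeomorphisms for which
$W^u(Q)\subset\overline{W^u(P)}$.
\end{teo}

This is the standard use of blenders. By \cite[Theorem 1]{BDK} the cycle can be made robust. A further perturbation gives a blender, homoclinically related to $P$, whose superposition region contains an arc of $W^s(Q)$. See \cite[Section 6.2]{BDV} and \cite[Section 5]{BD12}; the same step is used for the inverse map in \cite[Section 2.4]{CP}. The backward iterates of any curve crossing $W^u(Q)$ transversally accumulate on that arc, so the curve meets $\overline{W^u(P)}$.

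\section{Constructing a flow over the mapping torus}\label{s.flow}

Choose a sign $\eps(q)=\pm1$ for each singularity $q$. The construction has three parameters: a large speed $T$, chosen first, a large scale $R$, and $\eta\in[0,1]$.

Let $\ell=\log\lambda$ and $N=S\times\R/(z,s+\ell)\sim(\varphi(z),s)$. Given a flat chart $(x_0,y_0)$ of $S$, use on the fiber at height $s$ the coordinates
\[
x=Re^sx_0,\qquad y=Re^{-s}y_0,
\]
and the metric $dx^2+dy^2$. The suspension vector field becomes $\partial_s+x\partial_x-y\partial_y$. For a constant $c_0>0$, each singular orbit has a neighborhood $\{r\leq c_0R\}\times\R/\ell\ZZ$. In it, replace $\{r\leq r_0\}$ by $D$, and extend the suspension field as $\partial_s+Z$. We keep the name $N$ for the resulting smooth surface bundle. Points outside the interiors of the discs $D$ are called \emph{flat}.

We define a principal circle bundle $\pi:X\to N$. Over flat points it has coordinates $(s,x,y,t)$, $t\in\R/2\pi\ZZ$, and a change of sign of the chart acts by
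\[
(x,y,t)\mapsto(-x,-y,t+\pi).
\]
Near the singular orbit of $q$ it is modelled on $T^1\Pi\times\R/\ell\ZZ$. The two descriptions are glued by identifying $t$ with the unit vector
\[
v=\cos t\,\partial_x+\eps(q)\sin t\,\partial_y.
\]
Write $\partial_t$ for the generator of the circle action and $v^\perp=\partial v/\partial t$. The form $dt$ extends, by the Levi-Civita connection of $\Pi$, to a connection form $\psi$ on $X$. Each disc has total curvature $-\pi$. Hence $M=\{s=0\}\subset X$ is the circle bundle over $S$ with Euler number
\begin{equation}\label{e.euler}
e=-\tfrac12\sum_q\eps(q).
\end{equation}
Every integer with $|e|\leq2g-2$ arises in this way.

The flow is generated by
\[
W=Z^\sharp+TV+\eta\zeta,
\]
where the three terms are as follows.

The field $Z^\sharp$ is the horizontal lift of the suspension field plus $\Omega\,\partial_t$. Here $\Omega=\sin2t$ at flat points and $\Omega=-\langle\nabla_{v^\perp}Z,v\rangle$ over $\Pi$. The two formulas agree for both signs.

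The field $V$ is the geodesic vector field of $\Pi$ over the discs. At flat points,
\[
V=\cos t\,\partial_x+\sin t\,(-H_y\partial_x+H_x\partial_y),\qquad H=\eps(q)\,\chi\Big(\frac{\log r}{\log R}\Big)\,x .
\]
Here $\chi$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac12,\infty)$. We put $H=0$ away from the singular orbits. The formula is independent of the chart. So $V$ is the geodesic field for $r\leq R^{1/3}$, it equals $\cos t\,\partial_x$ for $r\geq R^{1/2}$, and it preserves volume.

Finally, $\zeta$ is the horizontal lift of a vector field tangent to the fibers of $N$. We ask that it have $C^3$-norm at most $1/R$, depend continuously on $R$, and have negative fiberwise divergence outside the discs $\{\rho\leq\frac12\}$. A small multiple of the gradient of the solution of a fiberwise Poisson equation will do.

Since $ds(W)=1$, the time $\ell$ map of $W$ restricts to a diffeomorphism $f:M\to M$. At all flat points we have exactly $t'=\sin2t$.

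Let $R\to\infty$ and center the coordinates at an arbitrary sequence of points of $X$. Along a subsequence, $W$ converges in $C^2$ on compact sets to one of two \emph{models}, where we omit the equation $s'=1$:
\begin{itemize}
\item[(I)] the field $Z^\sharp+TV$ on $T^1\Pi$, with $V$ the geodesic field;
\item[(II)] the system
\[
x'=x+T\cos t,\qquad y'=-y+bT\sin t,\qquad t'=\sin2t,
\]
for a constant $b\in[-1,1]$.
\end{itemize}
The first case occurs if the distance to the singular orbits stays bounded. Otherwise the second occurs, because $H_y$ and $H_x-\eps(q)\chi$ are $O(1/\log R)$ and the higher derivatives of $H$ tend to zero.

\section{Partial hyperbolicity}\label{s.ph}

For $w\in\ker ds$ put $m=\psi(w)$. At flat points put $w_x=dx(w)$ and $w_y=dy(w)$. Over $\Pi$ write $d\pi(w)=\alpha v+nv^\perp$. The linearization of model II is
\begin{equation}\label{e.linII}
w_x'=w_x-Tm\sin t,\qquad w_y'=-w_y+bTm\cos t,\qquad m'=2m\cos2t.
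\end{equation}
With $a=\langle\nabla_{v^\perp}Z,v^\perp\rangle$ and $c=\langle\nabla_vZ,v\rangle$, that of model I is
\begin{equation}\label{e.linI}
\begin{aligned}
\alpha'&=c\,\alpha,\\
n'&=a\,n+Tm+O(1)\alpha,\\
m'&=(\partial_t\Omega)\,m+Tk\,n+O(k)n+O(k)\alpha,
\end{aligned}
\end{equation}
with implied constants independent of $T$. The terms containing $T$ are the Jacobi equation. The other terms of the first two lines come from differentiating $\langle d\pi(w),v\rangle$ and $\langle d\pi(w),v^\perp\rangle$. The choice of $\Omega$ cancels the coefficient of $n$ in $\alpha'$. The other terms of the last line come from $L_{Z^\sharp}\psi=i_{Z^\sharp}d\psi+d\Omega$. Here $d\psi=O(k)$, and the horizontal derivative of $\Omega$ is $O(k)$ by Lemma \ref{l.cone}. At flat points $c=-a=\cos2t$.

Let $\omega=1+\frac12\cos2t$ at flat points, and extend it to a smooth positive function over $D$, independently of $R$. Call a solution $w(\tau)$ \emph{tame} on a time interval if $|w(\tau)|\exp(-\int_0^\tau\omega)$ is bounded there.

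\begin{lema}\label{l.models}
Let $T$ be large. Along any orbit of a model, no non-zero solution is tame on $\R$. The solutions tame in the past form a line $E^u$, which can be oriented so that its positive vectors satisfy:
\begin{enumerate}
\item $m\geq0$, with equality only at flat points where $\cos t=0$;
\item $w_x\sin t\leq0$ at flat points, with strict inequality if $m=0$;
\item in model I, $\alpha=0$, $n>0$ and $m\leq\kappa_0n$, where $\kappa_0$ is independent of $T$.
\end{enumerate}
\end{lema}

\begin{proof}
Consider model II. If $\cos t\equiv0$, the eigenvalues of \eqref{e.linII} are $1,-1,-2$ and $\omega=\frac12$. So $E^u=\R\partial_x$, which we orient by (ii). Otherwise $\sin t\to0$ and $\omega\to\frac32$ exponentially in the past. A solution tame in the past is then determined by $m$, which we take positive, and
\[
w_x(\tau)=-T\int_{-\infty}^\tau e^{\tau-\sigma}m(\sigma)\sin t(\sigma)\,d\sigma.
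\]
The sign of $\sin t$ is constant, so (ii) holds. If $\sin t\equiv0$, then $m$ grows like $e^{2\tau}$. If not, $|w_x|$ grows at least like $e^\tau$ while $\omega\to\frac12$. In neither case is the solution tame in the future.

Now consider model I. The function $u=J\langle\partial_\rho,v\rangle$ satisfies $Vu=J'\geq1$, and $Z^\sharp u=u\cos2t$ at flat points. For large $T$ we get $u'\geq1$ on the set $\{|u|\leq J(1)\}$, which contains $T^1D$. So every orbit is flat outside a bounded time interval.

At flat points $c-\omega\leq-\frac12$, so a solution tame in the past has $\alpha=0$. For large $|\tau|$ the remaining equations are
\[
n'=-n\cos2t+Tm,\qquad m'=2m\cos2t.
\]
If $\cos t\equiv0$ in the distant past, tameness means that $m=0$ there. Otherwise $\sin t\to0$, and the tame solutions form the line on which $m/n\to3/T$.

For large $T$, the coefficient of $n$ in $m'$ lies between $Tk/2$ and $2Tk$. The ratio $\kappa=m/n$ therefore satisfies $\kappa'\geq0$ when $\kappa=0$. For $\kappa\geq 0$ it satisfies
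\[
\kappa'\leq 2Tk+C\kappa-T\kappa^2.
\]
So the cone $\{n>0,\ 0\leq m\leq\kappa_0n\}$ is forward invariant for a large $\kappa_0$ independent of $T$. This proves (iii).

If $m=0$ at some time, then $m$ and $k$ vanish on the whole past orbit, and $\cos t\equiv0$ on it. This gives (i). Item (ii) follows since $w_x=-n\sin t$.

It remains to look at the future. If $\cos t\to0$, then $n$ grows at least like $e^\tau$ and the solution is not tame. Otherwise $\sin t\equiv0$ in the distant future. Then $m>0$ by (i), it grows like $e^{2\tau}$, and again the solution is not tame.
\end{proof}

\begin{prop}\label{p.ph}
For large $R$ and all $\eta\in[0,1]$, the flow preserves a dominated splitting $\ker ds=E^{cs}\oplus E^u$ with $E^u$ an expanded line field. Along sequences converging to a model, $E^u$ converges to the line of Lemma \ref{l.models}. Moreover, $E^u$ is oriented and homotopic to $\partial_t$ in $\ker ds$.
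\end{prop}

\begin{proof}
Trivialize $\ker ds$ along each orbit using $\psi$ and a parallel orthonormal frame of the surface. Subtract $\omega\,\mathrm{Id}$ from the linearized equation. Let $\cA$ be the set of limits of these systems as $R\to\infty$. It is compact and invariant, and it consists of systems coming from the models. By Lemma \ref{l.models}, none has a non-zero bounded solution.

The minimal subsets of $\cA$ are constant systems, with eigenvalues $(\frac12,-\frac12,-\frac52)$ or $(\frac12,-\frac32,-\frac52)$. So Theorem \ref{t.SS} applies. The rescaled derivative cocycle is hyperbolic for large $R$, with a one-dimensional unstable bundle that converges as stated. Since $\omega>0$, we get both domination and expansion.

Orient $E^u$ by $m-w_x\sin t>0$ at flat points and by $n>0$ over the discs. By Lemma \ref{l.models} and convergence, this is well defined and the positive direction is never $-\partial_t$. The linear homotopy to $\partial_t$ completes the proof.
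\end{proof}

\begin{prop}\label{p.area}
If $T$ and then $R$ are large, and $\eta>0$, the flow uniformly contracts area in $E^{cs}$.
\end{prop}

\begin{proof}
It suffices to show that $\int\dv W\,d\mu<\lambda^u(\mu)$ for each ergodic measure $\mu$, where $\lambda^u(\mu)>0$ is the exponent of $E^u$. We have
\[
\dv W=\partial_t\Omega+\dv Z+\eta\dv\zeta,
\]
where $\dv Z=0$ at flat points.

Follow a positive vector of $E^u$. At flat points $m'=(\partial_t\Omega)m$. Over the discs the last line of \eqref{e.linI} holds for $W$ too, because $L_\zeta\psi=O(k)$. There, for large $R$, we have $|\alpha|\leq n$ and $m\leq2\kappa_0n$. So for large $T$,
\[
m'\geq(\partial_t\Omega)m+\tfrac12Tk\,n.
\]
In particular $\{m>0\}$ is forward invariant, and has measure $0$ or $1$.

Suppose it has measure $1$. On this set $m'/m\geq\partial_t\Omega+Tk/4\kappa_0$. Since $|\dv Z|\leq Ck$, a large choice of $T$ gives
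\[
m'/m\ \geq\ \dv W+(k-\eta\dv\zeta).
\]
The last term is positive everywhere when $R$ is large. As $m\leq|w|$, Birkhoff's theorem gives the required inequality.

Suppose it has measure $0$. In the models, $m=0$ occurs only where the divergence is $-2$. By convergence, $\dv W<0$ on $\{m\leq0\}$ for large $R$, and the inequality holds again.
\end{proof}

From now on $T$ is fixed.

\section{Constructing barriers in the universal cover}\label{s.barriers}

To turn growth of length and area into growth of diameter, we need to know that unstable curves do not return close to themselves in the universal cover $\widetilde M$. We prove this by building separating surfaces transverse to $E^u$.

Call a local section $\sigma$ of $M\to S$ \emph{positive} if
\[
m>(\sigma^*\psi)(d\pi(w))
\]
for the positive vectors $w\in E^u$ along its graph. We use the same word in the models.

The three horizontal separatrices divide the cone into three half-planes. Fix one separatrix $A$, and use coordinates $(x,y)$, $y\geq0$, on the half-plane opposite to it. The following lemma is proved in Appendix \ref{appendix}.

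\begin{lema}\label{l.local}
There are $L>0$, a smooth odd non-decreasing function $\beta$ with $\beta'(0)>0$ and $\beta=\frac\pi2$ on $[L/2,\infty)$, and a unit vector field on $\Pi$ which is a positive section for model I. For $r\geq L$, this field is parallel to the outward direction of $A$ on the two half-planes adjacent to $A$, and equals
\[
-\sin\beta(x)\,\partial_x-\cos\beta(x)\,\partial_y
\]
on the opposite half-plane.
\end{lema}

A \emph{step} is a section of the form
\[
t=\sigma(x)=\pm\big(\tfrac\pi2+\beta(x-x_1)\big)
\]
over a flat region. For either sign $\eps(q)$, the last formula of the lemma is a step. Outside the strip $|x-x_1|\leq L$ a step has $\sin t=0$, and $\cos t\,\partial_x$ points towards the strip.

Steps are positive at all flat points of both models. Indeed, $\sigma'\sin\sigma\geq0$, and $\sigma'=0$ where $\sin\sigma=0$. Lemma \ref{l.models} gives $\sigma'w_x\leq0\leq m$. If $m=0$ then $\cos\sigma=0$, and the first inequality is strict.

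By compactness and Proposition \ref{p.ph}, all steps, and the section of Lemma \ref{l.local} over $\{r\leq L\}$, are positive for $f$ when $R$ is large. Their angle with $E^u$ is bounded below independently of $R$ and $\eta$.

\begin{lema}\label{l.barrier}
There is $L_1$ such that, for large $R$, there is a family of global sections of $\widetilde M\to\tilde S$ which are positive, with angle to $E^u$ bounded below. Their graphs pass arbitrarily close to every point that projects at distance more than $L_1$ from the singularities.
\end{lema}

\begin{proof}
Choose a regular vertical line $\Gamma_0\subset\tilde S$ and let $G=d_x(\cdot,\Gamma_0)$. At a singularity $q$, the function $G$ initially decreases along exactly one horizontal separatrix $A(q)$. Let $\Gamma$ be the union of $\Gamma_0$ and, for each $q$, the vertical separatrix opposite to $A(q)$.

The function $G$ is the distance to a point in a tree. So off $\Gamma$ it is locally $\pm x+\mathrm{const}$, and across $\Gamma$ it is $|x-x_1|+\mathrm{const}$. It is also convex along horizontal segments. Hence \emph{a regular horizontal segment meets $\Gamma$ at most once.}

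It follows that a flat rectangle meets $\Gamma$ in at most one vertical segment. Likewise, in a neighborhood of $q$ of size comparable to $R$, the set $\Gamma$ consists of the separatrix issued from $q$ and at most one other vertical segment, which crosses $A(q)$.

If that segment passes within $3L$ of $q$, push it horizontally away from $q$, so that it stays at distance at least $3L$. This can be done inside $\{r\leq L_1/2\}$ with slope $O(L/L_1)$ relative to the vertical. After these moves, the strips of half-width $L$ around the curves of $\Gamma$ are disjoint. Each avoids the discs $\{r\leq L\}$, except the one where it starts.

Define a section as follows.
\begin{itemize}
\item Over each disc $\{r\leq L\}$, use Lemma \ref{l.local} with $A=A(q)$.
\item Along the strip issued from $q$, continue the step given by that lemma, centered on the displaced curve. Along $\Gamma_0$, use a step of either sign.
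\item Elsewhere take $\sin t=0$ and $\cos t\,\partial_x=-\nabla G$, with the regions between the curves displaced together with the curves.
\end{itemize}
The pieces agree where they meet, because $-\nabla G$ points towards $\Gamma$ from both sides and points outward along $A(q)$. We get a smooth section of the circle bundle over $\tilde S$, and it lifts to $\widetilde M$. If $L_1$ is large, the bending is small compared with the angle bound above, so the section is uniformly positive.

Finally, the two steps along $\Gamma_0$ together take all values of $t$. Regular vertical lines are dense, and no displacement occurs far from the singularities. This gives the last assertion.
\end{proof}

\begin{prop}\label{p.noloops}
For large $R$, no closed curve in $\widetilde M$ is positively tangent to a sufficiently narrow cone field around $E^u$.
\end{prop}

\begin{proof}
In model I, a bounded forward orbit is eventually flat. By the explicit equations it converges to one of finitely many hyperbolic equilibria. Vectors tangent to their stable manifolds are tame in the future, so they do not lie in $E^u$. Hence an arc tangent to $E^u$ contains only countably many points with bounded forward orbit.

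By a limit argument, there is $n_0$ with the following property for large $R$. Every unit arc tangent to $E^u$ has an image under some $f^n$, $0\leq n\leq n_0$, containing a point at distance more than $L_1$ from the singular fibers. The same then holds for unit arcs tangent to a narrow enough cone.

Suppose that a closed curve in $\widetilde M$ is positively tangent to a very narrow cone. One of its first $n_0$ images contains such a point, and so crosses one of the graphs of Lemma \ref{l.barrier}. That graph separates $\widetilde M$, and the curve can cross it in one direction only. This is impossible.
\end{proof}

Fix $R$ large and $\eta>0$. Choose a strictly invariant positive cone field $\cC$ around $E^u$, strictly inside the one of Proposition \ref{p.noloops}. Choose also a narrow cone field around $E^{cs}$, strictly invariant under $Df^{-1}$. We call arcs and discs tangent to these cones \emph{$u$-arcs} and \emph{$cs$-discs}. For every $h$ which is $C^1$-close to $f$, the length of $u$-arcs grows exponentially under $h$. By Proposition \ref{p.area}, the area of $cs$-discs grows exponentially under $h^{-1}$.

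\begin{prop}\label{p.growth}
Let $h$ be $C^1$-close to $f$, with lift $\tilde h$. Let $I$ be a $u$-arc and $\Delta$ a small $cs$-disc in $\widetilde M$. Then the projections to $\tilde S$ of the sets $\tilde h^n(I)$, $n\geq0$, have unbounded diameters. So do those of the sets $\tilde h^{-n}(\Delta)$.
\end{prop}

\begin{proof}
For each $\delta>0$ there is $\delta'>0$ such that a $u$-arc of length at least $\delta$ has endpoints at distance at least $\delta'$. Otherwise a $C^1$-small change of a final piece would close it up inside the cone of Proposition \ref{p.noloops}. So the unit neighborhood of $\tilde h^n(I)$ has exponentially large volume.

For the same reason, a small $cs$-disc $\Delta$ meets each $u$-arc at most once. By invariance of $\cC$, so does $\tilde h^{-n}(\Delta)$. Flowing $\tilde h^{-n}(\Delta)$ for unit time along a smooth unit vector field in $\cC$ is therefore injective, with Jacobian bounded below. So its unit neighborhood also has exponentially large volume.

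Suppose that the projections of either sequence have bounded diameters. Let $\gamma$ be the central deck transformation given by the fiber. There is a compact set $B$ such that, up to a deck transformation, the $n$-th set lies in $\bigcup_{|i|\leq j_n}\gamma^iB$ for some $j_n$. The maps $\tilde h^{\pm1}$ commute with $\gamma$, and $\tilde h^{\pm1}(B)$ meets finitely many translates of $B$. So we can take $j_{n+1}\leq j_n+\mathrm{const}$. The volumes then grow at most linearly, a contradiction.
\end{proof}

\section{Finding dense invariant manifolds}\label{s.dense}

The suspension orbit of $o$ is at distance comparable to $R$ from the singular orbits. Near the fiber of $o$, and for $\eta=0$, the map $f$ is the time $\ell$ map of model II with $b=0$, followed by $(x,y,t)\mapsto(-x,-y,t+\pi)$. It has two hyperbolic orbits of period two,
\[
P=\{(0,0,\pm\tfrac\pi2)\},\qquad Q=\{(-T,0,0),(T,0,\pi)\},
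\]
with stable dimensions $2$ and $1$. The bounded orbits of this local model form the circle
\begin{equation}\label{e.circle}
y=0,\qquad x=-T\int_0^\infty e^{-\sigma}\cos t(\sigma)\,d\sigma,
\end{equation}
parametrized by $t(0)$. It consists of $P$, $Q$, and four arcs along which $W^u(Q)$ meets $W^s(P)$ transversally. For large $R$, the orbits $P,Q$ and these intersections persist for all $\eta\in[0,1]$.

\begin{prop}\label{p.dense}
Let $R$ be large and $\eta>0$. For every $h$ which is $C^1$-close to $f$, the sets $W^s(P)$ and $W^u(P)\cup W^u(Q)$ are dense in $M$.
\end{prop}

\begin{proof}
Identify $D$ with $\{r\leq r_0\}$ by a fixed Lipschitz homeomorphism, and measure distances in $\tilde S$ at scale $R$. The projection of $W$ differs from the suspension field by an amount bounded independently of $R$. So there is $C$, independent of $R$, such that corresponding lifts satisfy
\begin{equation}\label{e.shadow}
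d(\pi\tilde h^{\pm1}(\xi),\tilde\varphi^{\pm1}\pi(\xi))\leq C\qquad\text{for all }\xi\in\widetilde M .
\end{equation}
Fix $K>T+C/(1-\lambda^{-1})$. Let $U\subset M$ be the preimage of the closed ball of radius $2K$ about $o$.

In the local model, the chain recurrent set of the maximal invariant set of $U$ is $P\cup Q$. For large $R$, the map $h$ is $C^1$-close to that model near $U$. So the limit set of a half-orbit of $h$ contained in $U$ is close to $P\cup Q$. By hyperbolicity it equals $P$ or $Q$.

Let $\Delta\subset\widetilde M$ be a small closed $cs$-disc. By \eqref{e.shadow}, the $d_x$-diameters of $\pi\tilde h^{-n}(\Delta)$ are bounded. By Proposition \ref{p.growth} and Fact \ref{f.trees}, their $d_y$-diameters are unbounded. Replace $\Delta$ by an iterate containing two points at $d_y$-distance greater than $3K$.

The horizontal leaf of $o$ is dense. So there is a lift $\tilde o$ whose horizontal leaf separates the projections of these two points, and is at $d_y$-distance greater than $K$ from both. Change the lifts so that $\tilde\varphi(\tilde o)=\tilde o$. Let $Y$ be the signed $d_y$-distance to this leaf, and put $Y_n(\xi)=(-1)^nY(\pi\tilde h^{-n}(\xi))$. Then
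\[
|Y_{n+1}-\lambda Y_n|\leq C.
\]
If $Y_n>K$ for some $n$, the sequence tends to $+\infty$. If $Y_n<-K$, it tends to $-\infty$. These conditions define disjoint non-empty open subsets of $\Delta$. By connectedness, some $\xi\in\Delta$ has $|Y_n(\xi)|\leq K$ for all $n\geq0$.

By \eqref{e.shadow} we also have $d_x(\pi\tilde h^{-n}(\xi),\tilde o)\leq K$ for large $n$. So the backward orbit of the image of $\xi$ in $M$ eventually stays in $U$, and this point lies in $W^u(P)\cup W^u(Q)$. Thus that set meets every $cs$-disc, and it is dense.

The same argument, with forward iterates of $u$-arcs and the vertical leaf of $o$, shows that $W^s(P)\cup W^s(Q)$ is dense. Since $W^u(Q)$ meets $W^s(P)$ transversally, the inclination lemma gives $W^s(Q)\subset\overline{W^s(P)}$.
\end{proof}

To remove $W^u(Q)$ from the statement we need a connection from $P$ to $Q$. It is supplied by the geodesic through the center of $D$, which comes in vertically and leaves horizontally.

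\begin{prop}\label{p.cycle}
There are arbitrarily large $R$, and $\eta>0$, for which $f$ satisfies the hypotheses of Theorem \ref{t.blender}.
\end{prop}

\begin{proof}
Take first $\eta=0$. Outside the regions $r\leq R^{1/2}$, the flow on $\{\cos t=0\}$ is the suspension flow. On $\{\sin t=0\}$ it is the suspension flow in the coordinates $(x+T\cos t,y)$. A homoclinic orbit of $o$ for $\varphi$ thus gives, for large $R$, a homoclinic orbit of $P$. It is transverse because $W^u(P)$ and $W^s(P)$ are tangent to $E^u$ and $E^{cs}$.

Fix a singularity $q$ and a reflection axis, made of a vertical separatrix $A_-$ and a horizontal separatrix $A_+$. Choose a point $z_-\in A_-$ on the horizontal leaf of $o$, and a point $z_+\in A_+$ on the vertical leaf of $o$. After iterating, we may assume their distances to $q$ along the separatrices are $Rr_\pm$, with $r_\pm<c_0/10$ independent of $R$. The backward suspension orbit of $z_-$ and the forward suspension orbit of $z_+$ stay at distance comparable to $R$ from the singular orbits. For large $R$ it follows that:
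\begin{itemize}
\item $W^u(P)$ contains the point $\xi$ over $z_-$ whose vector $v$ points to $q$;
\item $W^s(Q)$ contains a vertical segment $I$ in the surface $\{\sin t=0\}$, crossing $A_+$ at $r=Rr_+-T$, with $v$ pointing away from $q$.
\end{itemize}

By symmetry, the orbit of $\xi$ remains tangent to the axis. It approaches $D$ with $r'=-r-T\chi$, crosses it in a time independent of $R$, and leaves with $r'=r+T$ and $\sin t=0$. The time it takes to reach $r=Rr_+-T$ is a continuous function
\[
\Theta(R)=2\log R+O(1).
\]
For every large integer $j$ there is an interval $[R_1,R_2]$ on which $|\Theta-j\ell|\leq1$, and at whose ends $\Theta-j\ell$ equals $-1$ and $1$. As $R$ runs over it, $f^j(\xi)$ moves in the surface $\{\sin t=0\}$ from one side of $I$ to the other.

This crossing persists for small $\eta>0$. Indeed, $E^u$ is transverse to that surface by Lemma \ref{l.models}(i). So $W^u(P)$ still meets it at a point close to $f^j(\xi)$, depending continuously on $R\in[R_1,R_2]$. The equation $t'=\sin2t$ is unchanged, so the continuations of $Q$ and $I$ stay in the surface. The intermediate value theorem gives $R$ with $W^u(P)\cap W^s(Q)\neq\emptyset$. The other intersections required are transverse, and they persist.
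\end{proof}

\section{Proof of Theorems \ref{t.A} and \ref{t.B}}\label{s.proofs}

\begin{proof}[Proof of Theorem \ref{t.B}]
Choose the signs so that \eqref{e.euler} is the given Euler number, and take $f$ as in Proposition \ref{p.cycle}. By Theorem \ref{t.blender} and Proposition \ref{p.dense}, there is a non-empty $C^1$-open set of diffeomorphisms, arbitrarily close to $f$, for which both $W^s(P)$ and $W^u(P)$ are dense.

These maps are transitive. Any non-empty open set meets $W^s(P)$, so its forward iterates accumulate on all of $W^u(P)$. Take a smooth map $h$ in this open set. It is robustly transitive and partially hyperbolic, and by \eqref{e.shadow} it induces $\varphi$ in the base.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Apply the construction with $e=0$. The map $h$ is close to $f$, so it is the return map to $M$ of a smooth vector field $W_h$ on $X$ with $ds(W_h)=1$. Its splitting of $\ker ds$ is close to that of $W$. By Proposition \ref{p.ph},
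\begin{equation}\label{e.bundle}
E^{cs}\cong\ker ds/E^u\cong\ker ds/\R\partial_t=\pi^*TS,
\end{equation}
where $TS$ denotes the tangent bundle to the fibers of $N$.

The hypothesis on homology passes to powers and gives $b_1(N)=1$. The Euler class of $X\to N$ vanishes on the fiber $S$, so it is torsion. Hence $X$ has a closed connection form $\psi_0$, and $H^1(X;\R)$ is spanned by $[ds]$ and $[\psi_0]$.

Choose a small $\delta>0$ such that $ds+\delta\psi_0$ is positive on $W_h$ and its class is a multiple of an integral class. This form defines a fibration of $X$ over the circle. A connected fiber $M'$ is a global cross section of $W_h$. It is also transverse to $\partial_t$, so $\pi:M'\to N$ is a finite covering. Thus $M'$ is hyperbolic \cite{Th}. Let $f'$ be the return map to $M'$.

The map $f'$ is robustly transitive. To see this, write a $C^1$-small perturbation as $u\circ f'$. Using the exponential map, join the identity to $u$ by a $C^1$-small isotopy, and insert this isotopy in a flow collar of $M'$. We obtain an oriented $C^1$ foliation of $X$ by curves. Its return map to $M'$ is $u\circ f'$, and its return map to $M$ is $C^1$-close to $h$. The latter is transitive. So the foliation has a dense leaf, and $u\circ f'$ is transitive.

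Both $TM'$ and $\ker ds|_{M'}$ are identified with $TX/\R W_h$ along $M'$. So $f'$ is partially hyperbolic, with center-stable bundle given by \eqref{e.bundle}. On a component $S'\subset M'$ of the preimage of $S$, this bundle has Euler number $\pm\chi(S')\neq0$. Its Euler class is therefore not torsion. The same holds for finite lifts and iterates.

Finally, consider a path of diffeomorphisms with a dominated splitting, starting at such a map. The parameters admitting a splitting of dimensions $(2,1)$ form an open set, and so do those admitting one of dimensions $(1,2)$. These sets cover the path. At a common parameter the plane field of the first splitting would contain a line field, so its Euler class would be torsion.

That class is constant on the component of the first set containing the initial parameter. This component therefore misses the second set, so it is closed and is the whole path. In particular, no map on the path is strongly partially hyperbolic.
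\end{proof}

\section{Further properties and discussions}\label{s.further}

The incoherence theorem of \cite{BFFP} assumes three invariant bundles. Its conclusion holds for our examples too, because of a cusp like the one in \cite{HHU}.

\begin{prop}
For the diffeomorphisms constructed in the proof of Theorem \ref{t.B}, there is no foliation tangent to $E^{cs}$.
\end{prop}

\begin{proof}
Let $Q_0=(-T,0,0)$. In the local model, two arcs $c_\pm$ of \eqref{e.circle} join $Q_0$ to the two points of $P$. They lie in $\{x>-T\}$, while the local strong unstable curve of $Q_0$ lies in $\{x\leq-T\}$. So in $W^u_{\mathrm{loc}}(Q_0)$ they leave $Q_0$ on the same side of that curve. This persists under $C^1$-small perturbations.

Suppose there is a foliation tangent to $E^{cs}$. Short curves tangent to $E^{cs}$ and starting on $W^s_{\mathrm{loc}}(P)$ are contracted. So the leaves coincide locally with $W^s(P)$ at its points, and each of $c_\pm$ lies in a leaf. Near $Q_0$, both arcs must then lie in the plaque of $Q_0$. This plaque meets $W^u_{\mathrm{loc}}(Q_0)$ in a single arc, transverse to the strong unstable curve. Hence $c_+=c_-$ near $Q_0$. This is impossible, since they lie in the stable manifolds of different points.
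\end{proof}

Three questions are not settled here. First, Theorem \ref{t.A} separates the diffeomorphisms from those modelled on Anosov flows, but the same manifolds might carry Anosov flows for unrelated reasons. We do not know a hyperbolic example where they provably do not.

Second, we have not shown that the Milnor--Wood inequality is necessary in Theorem \ref{t.B}. It is exactly the range that our choices of signs produce.

Third, the construction is dissipative. It would be interesting to know whether the same manifolds carry stably ergodic diffeomorphisms.

\appendix
\section{The smoothed cone}\label{appendix}

\begin{proof}[Proof of Lemma \ref{l.cone}]
Let $k_0$ be a smooth even function, positive on $(-1,1)$, zero elsewhere, and non-increasing on $[0,1]$. Put $k=\nu k_0$ and solve
\[
J''=kJ,\qquad J(0)=0,\qquad J'(0)=1.
\]
As $\nu$ goes from $0$ to $\infty$, the value $J'(1)$ goes continuously from $1$ to $\infty$. Choose $\nu$ so that $J'(1)=\frac32$. For $\rho\geq1$ we then have $J=\frac32r$, where $r=\rho-1+r_0$ and $r_0=\frac23J(1)$. This is the cone of angle $3\pi$.

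On a thin collar of $\partial D$ inside $D$, define $Z$ by the same formula in the coordinates $(r,\theta)$ as outside. Extend it smoothly over $D$, and average over the group generated by the reflections.

On the collar, $j=J-\frac32r$ satisfies $j''=kJ$ and $j(1)=j'(1)=0$. Since $k$ is non-increasing, $|j|+|j'|+|j''|\leq Ck$. The tensors $\dv Z$ and $\nabla^2Z$ involve at most two derivatives of the metric, and they vanish for the flat metric. So they are $O(k)$ on the collar. On the rest of $D$ the function $k$ is bounded below, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.local}]
By Lemma \ref{l.models}(iii), a unit vector field $v$ is a positive section exactly when $m>n\dv v$. By Lemma \ref{l.models}(i), this holds if $\dv v\leq0$ everywhere and $\dv v<0$ at the flat points where $v$ is vertical.

Take a vertical line crossing $A$ outside $D$. Since $\Pi$ is a complete plane of non-positive curvature, the geodesics orthogonal to this line foliate it. Let $v$ be their unit tangent field, oriented by the outward direction of $A$. The geodesics missing the interior of $D$ are horizontal lines in the half-planes adjacent to $A$. By the Jacobi equation, $\kappa=-\dv v$ is non-negative. It is positive at every point whose forward geodesic meets the interior of $D$, and there it is at most the inverse of the distance to $D$. In particular $v$ is a positive section.

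In the region $y>r_0$ of the opposite half-plane, all these geodesics head towards $D$. So there
\[
v=-(\sin B,\cos B),\qquad |B|<\tfrac\pi2,\qquad \nabla B=\kappa\,(\cos B,-\sin B),\qquad\kappa>0.
\]
Choose a smooth function $Y$ with $0\leq Y'\leq1$, equal to $y$ for $y\leq2r_0$ and constant for $y\geq3r_0$. Replace $B(x,y)$ by $B(x,Y(y))$. The new field has divergence
\[
-\kappa\,(\cos^2B+Y'\sin^2B)<0,
\]
where $\kappa$ and $B$ are evaluated at $(x,Y(y))$. So it is still a positive section. For $y\geq3r_0$ it depends only on $x$, and $B$ is odd with $\partial_xB>0$.

Along each of the other two horizontal separatrices, use the flat chart formed by the two half-planes that it bounds. Every non-horizontal geodesic of the foliation meets $D$, and $Y$ is bounded. So the angle between the new field and the horizontal is $O(1/|x|)$, together with its derivative, uniformly in $y$.

At flat points with $|\cos t|\geq\frac12$, the ratio $m/|w|$ is bounded below on $E^u$. This follows from Lemma \ref{l.models}(i) and the compactness of the set $\cA$ in the proof of Proposition \ref{p.ph}. We may therefore multiply that angle by a non-increasing cutoff function of $|x|$, with its transition far out, and keep a positive section. The profile in $x$ stays odd and non-decreasing. The resulting field has the stated form for $r\geq L$, if $L$ is large.
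\end{proof}

\end{document}
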